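\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\rr}{\mathsf r}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp local smoothing of quantum Schr\"odinger groups]{Sharp local smoothing estimates of periodic quantum Schr\"odinger groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp local smoothing estimates for the Schr\"odinger groups generated by a trace-preserving action of the torus $\T^d$ on an arbitrary semifinite von Neumann algebra. In dimensions $d\le3$ the result covers all $2\le p<\infty$. In particular, only an arbitrarily small loss of regularity occurs for $2\le p\le 2+4/d$. In higher dimensions the result is sharp for $p\ge10/3$. We deduce sharp noncommutative Schr\"odinger maximal inequalities. The Strichartz estimate behind the scalar result fails for matrix-valued functions when $d\ge2$. We replace it by an inequality that compares the solution at one time with its average over shifts by fractions with prime denominators. This inequality comes from a sieve and an operator-valued Kakeya estimate over finite fields. The results apply to operator-valued functions, quantum tori, matrix algebras and group von Neumann algebras.
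\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
A solution of the Schr\"odinger equation can focus, and so the propagator loses derivatives on $L_p$ when $p\neq2$. Miyachi \cite{Mi} found the exact loss at a fixed time on $\mathbb R^n$. Fan, Hong and Wang \cite{FHW} extended this estimate to generators $L$ of a class of Markov semigroups on semifinite von Neumann algebras. They showed that
\begin{equation}\label{fixed}
\|e^{itL}(I+L)^{-s}f\|_p\le C(1+|t|)^{\sigma_p}\|f\|_p,\qquad s\ge\sigma_p=n\Big|\frac12-\frac1p\Big| ,
\end{equation}
where $n$ is a dimension attached to $L$. They presented \eqref{fixed} as a first step towards two harder problems: noncommutative local smoothing and the noncommutative Schr\"odinger maximal inequality.

Local smoothing asks how much of the loss disappears when one integrates in time. The question goes back to Sogge \cite{So} for the wave equation; see Rogers \cite{R} for the Schr\"odinger equation. A proof of the scalar Euclidean conjecture for waves in all dimensions has recently been given in \cite{O}. Much less is available for operators. Hong, Lai and Wang \cite{HLW} proved a partial estimate for planar waves, and Lai and Liu \cite{LL} obtained the sharp planar range. Both works pass through $L_4$. We know of no earlier result giving the full range of noncommutative local smoothing for a Schr\"odinger equation in dimension two or more, with bounds uniform in the algebra.

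This article solves the periodic problem in dimensions two and three. For scalar functions on $\T^d$ with frequencies of size at most $N$, Bourgain \cite{B} (for $d\le2$) and Bourgain--Demeter \cite{BD} proved that
\begin{equation}\label{BD}
\|e^{it\Delta}f\|_{L_p(\T^{d+1})}\le C_\eps N^\eps\Big(\sum_k|\hat f(k)|^2\Big)^{1/2},\qquad 2\le p\le p_d:=2+\frac4d .
\end{equation}
See \cite{HK} for the optimal constant when $d=2$. The right-hand side is at most $C_\eps N^\eps\|f\|_p$, so sharp scalar local smoothing follows at once.

This route is closed for operator-valued functions. The square functions controlled by $\|f\|_p$ are the row and column ones. With these on the right, \eqref{BD} fails by a power of $N$ for every $p>2$ and $d\ge2$ (Proposition \ref{failure}). The reason is that the paraboloid contains large sumsets, an obstruction familiar from Harcharras's work \cite{Ha} on noncommutative $\Lambda(p)$ sets. We show that local smoothing nevertheless holds, with the scalar exponents.

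\subsection{Main result}
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Let $\alpha$ be a weak-$*$ continuous action of $\T^d=\mathbb R^d/\Z^d$ on $\M$ by trace-preserving automorphisms. Write $e(s)=e^{2\pi is}$. For $f\in L_p(\M)$ and a symbol $m$ on $\Z^d$, put
$$\hat f(k)=\int_{\T^d}\alpha_z(f)e(-k\cdot z)\,dz,\qquad m(D)f=\sum_{k\in\Z^d}m(k)\hat f(k).$$
The operator $L=|D|^2$ generates a Markov semigroup. Let $Q$ be a quadratic form on $\Z^d$ with integer coefficients, of any signature. The choice $Q(k)=|k|^2$ gives $e^{itQ(D)}=e^{itL}$. We define $e^{itQ(D)}(I+L)^{-s}f$ as the sum of its dyadic frequency pieces, which converges in the norms considered below.

By transference, the problem becomes one about the Schur multipliers $e(t\,x\cdot y)$ with $x,y\in\Z^d\cap[-N,N]^d$. Let $\phi(t)$ be the $p_d$-th power of the $L_{p_d}$ norm of a matrix after such a multiplier is applied. We show that $\int_0^1\phi\lesssim N^\eps\phi(0)$ in three steps.

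\smallskip
\noindent{\bf Step 1:} Estimate the average of $\phi(t+j/\ell)$ over $j$ for one prime $\ell$.

This is a Kakeya problem over $\Z/\ell\Z$ in which the lines carry operator weights. We use C\'ordoba's argument \cite{C} when $d\le2$. When $d=3$ we prove an operator version of Wolff's hairbrush estimate \cite{W}; see \cite{MT,W2} for the scalar estimate over finite fields. The resulting bound loses a factor $\ell$, but it involves only the parts of the Gram matrices whose index differences are divisible by $\ell$.

\smallskip
\noindent{\bf Step 2:} Average over the primes $\ell$ of size $K=N^\delta$.

A nonzero integer has few prime factors of this size. This is the simplest form of the large sieve \cite{Mo}, and it recovers the factor $\ell$. We get $\mu*\phi\le(\log N)^C\phi$ up to lower-dimensional terms, where $\mu$ is the natural probability measure on the fractions $j/\ell$.

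\smallskip
\noindent{\bf Step 3:} Iterate.

A convolution power of $\mu$ of order $O(1/\delta)$ is equidistributed at scale $N^{-2}$. The idea of approximating Lebesgue measure by fractions with selected denominators is familiar from Jutila's circle method \cite{Ju}. The lower-dimensional terms cost a fixed power of $K$, which does not compound under the iteration.

\begin{theorem}\label{main}
Suppose that $1\le d\le3$ and $2\le p<\infty$, or that $d\ge4$ and $10/3\le p<\infty$. If
$$s>s_p:=\max\Big\{0,\ \frac d4-\frac{d+2}{2p}\Big\},$$
then for all $f\in L_p(\M)$,
$$\Big(\int_0^{2\pi}\big\|e^{itQ(D)}(I+L)^{-s}f\big\|_p^p\,dt\Big)^{1/p}\le C\|f\|_p .$$
The constant depends only on $d,p,s$ and $Q$.
\end{theorem}

The second result is a maximal inequality. We state it by means of majorants, which is equivalent to an estimate in $L_p(\M;\ell_\infty)$; see \cite{JX}.

\begin{theorem}\label{maximal}
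Let $\max\{p_d,10/3\}\le p<\infty$ and $s>\frac d2(\frac12-\frac1p)$. For $f\in L_p(\M)$ put $u(t)=e^{itQ(D)}(I+L)^{-s}f$. There is a positive $a\in L_p(\M)$ with $\|a\|_p\le C\|f\|_p$ such that
$$-a\le\operatorname{Re}u(t)\le a,\qquad -a\le\operatorname{Im}u(t)\le a\qquad\text{for all }t\in\mathbb R .$$
The constant depends only on $d,p,s$ and $Q$.
\end{theorem}

\begin{remark}
Neither threshold can be lowered, even for scalar functions on $\T^d$ (Proposition \ref{sharp}). In the periodic setting the worst fixed time requires the order $\sigma_p/2$, with $n=d$. Theorem \ref{main} gains $1/p$ over this for $p\ge p_d$, and removes all but an arbitrarily small loss for $p\le p_d$. Theorem \ref{maximal} says that the supremum in time costs no more than the worst fixed time.
\end{remark}

\begin{remark}
We do not settle the case $d\ge4$, $2<p<10/3$, or the endpoint values of $s$. The method uses periodicity, and it does not settle the Euclidean operator-valued problem. Theorem \ref{maximal} concerns $L_p$ data; for the scalar periodic problem with $L_2$-Sobolev data see \cite{CGZ,GT}.
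\end{remark}

\subsection{Applications}
The only structure required is a torus action, so the theorems cover the following models. Details are in Section \ref{Appi}.

\smallskip
\noindent{\bf Example A. Operator-valued setting.}
We obtain the completely bounded form of sharp local smoothing on $\T^2$ and $\T^3$. For indefinite $Q$ the estimate \eqref{BD} is false, so even the scalar statement does not follow from it.

\smallskip
\noindent{\bf Example B. Quantum tori.}
The estimates hold on $\T^d_\theta$ with operator coefficients, uniformly in $\theta$.

\smallskip
\noindent{\bf Example C. Matrix algebras.}
We obtain sharp time-averaged estimates for the Schur multipliers $e^{it|x-y|^2}$ on Schatten classes over $\Z^d$.

\smallskip
\noindent{\bf Example D. Group von Neumann algebras.}
The estimates hold for the length $|b(g)|^2$, where $b$ is a homomorphism from any discrete group to $\Z^d$.

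\subsection{Notation and structure of the paper}
We refer to \cite{PX} for noncommutative $L_p$ spaces and their real and complex interpolation. The notation $A\lesssim B$ means $A\le CB$. The notation $A\lessapprox B$ means $A\le C(\log N)^CB$. Constants never depend on $N$, on $K$ or on the algebra.

Section \ref{tools} introduces Schur flows and proves the Kakeya and sieve estimates. Section \ref{proof} proves Theorems \ref{main} and \ref{maximal}. Section \ref{Appi} contains the applications and the examples showing sharpness.

\section{Schur flows and operator-valued Kakeya estimates}\label{tools}

\subsection{Schur flows}
Let $(\N,\tau)$ be a semifinite von Neumann algebra. Let $(\rr_x)$ and $(\cc_y)$ be two families of pairwise orthogonal projections in $\N$, each with sum $1$, indexed by $\Z^d\cap[-N,N]^d$. Some of them may vanish. We call
$$\Phi_tA=\sum_{x,y}e(t\,x\cdot y)\,\rr_xA\cc_y,\qquad t\in\T,$$
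a \emph{Schur flow of dimension $d$ and height $N$}. It is a group of unitaries on $L_2(\N)$. Theorem \ref{main} will be deduced from the following result.

\begin{theorem}\label{schur}
Let $d$ and $p$ be as in Theorem \ref{main} and let $\eps>0$. Every Schur flow of dimension $d$ and height $N\ge1$ satisfies
$$\Big(\int_\T\|\Phi_tA\|_p^p\,dt\Big)^{1/p}\le C_{d,p,\eps}N^{2s_p+\eps}\|A\|_p,\qquad A\in L_p(\N).$$
\end{theorem}

We begin with some elementary bounds.

\begin{lemma}\label{elem}
Let $2\le p<\infty$.
\begin{enumerate}
\item[(i)] If $r_1,\dots,r_n$ are orthogonal projections with sum $1$, then
$$\sum_c\|Ar_c\|_p^p\le\|A\|_p^p\le n^{p/2-1}\sum_c\|Ar_c\|_p^p,\qquad \|A\|_\infty^2\le n\max_c\|Ar_c\|_\infty^2 .$$
The same holds with $r_cA$ in place of $Ar_c$.
\item[(ii)] $\|\Phi_tA\|_\infty\le(2N+1)^{d/2}\|A\|_\infty$, and $\|\Phi_{j/\ell}A\|_\infty\le\ell^{d/2}\|A\|_\infty$ for integers $j$ and $\ell\ge1$.
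\item[(iii)] $\|\Phi_tA\|_p\le\exp(2\pi dN^2|t|)\|A\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in (i) holds because $Z\mapsto\sum_c r_cZr_c$ is contractive on $L_{p/2}$. The others follow from $AA^*=\sum_cAr_cA^*$ and the triangle inequality.

The element $(\Phi_tA)\cc_y$ equals $A\cc_y$ multiplied on the left by the unitary $\sum_xe(t\,x\cdot y)\rr_x$. When $t=j/\ell$, this unitary depends only on $y$ modulo $\ell$. So (ii) follows from (i).

The generator of $\Phi$ is $A\mapsto2\pi i\sum_{a=1}^dX_aAY_a$, where $X_a=\sum_xx_a\rr_x$ and $Y_a=\sum_yy_a\cc_y$ have norm at most $N$. This gives (iii).
\end{proof}

For a prime $\ell$ define the trace-preserving conditional expectations
$$\E_\ell(Z)=\sum_{x_1\equiv x_1'\ (\ell)}\rr_xZ\rr_{x'},\qquad \E'_\ell(Z)=\sum_{y_d\equiv y_d'\ (\ell)}\cc_yZ\cc_{y'} .$$
The maps $\E_\infty$ and $\E'_\infty$ are defined in the same way, with equality in place of congruence.

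\subsection{Lines with operator weights}
Let $\ell$ be a prime, $\F=\Z/\ell\Z$ and $n\in\{1,2\}$. By a \emph{line} we mean a set
$$\gamma=\{(b+jy,j):j\in\F\}\subset\F^{n+1},\qquad b,y\in\F^n .$$
Give each line a weight $g_\gamma\ge0$ in $L_1(\N)\cap\N$, and put
$$\rho(w)=\sum_{\gamma\ni w}g_\gamma\quad(w\in\F^{n+1}),\qquad m=\sum_\gamma\tau(g_\gamma).$$

\begin{lemma}\label{cordoba}
If $g_\gamma\le S$ for all $\gamma$ and $\sum_\gamma g_\gamma\le\ell^nD$, where $S,D>0$, then
$$\sum_w\tau(\rho(w)^2)\le\ell m\,(S+\ell^{n-1}D).$$
\end{lemma}

\begin{proof}
Distinct lines share at most one point, and $\tau(g_\gamma g_{\gamma'})\ge0$. So the sum is at most $\ell\sum_\gamma\tau(g_\gamma^2)+\tau\big((\sum_\gamma g_\gamma)^2\big)$.
\end{proof}

The next lemma is the hairbrush estimate. In the scalar proof one discards the lines that meet a level set of $\rho$ too rarely. That is not possible here, since a vector may have a small component in the level projection at every point of its line. We reweight the lines instead.

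\begin{lemma}\label{hairbrush}
Let $n=2$. If $\rho(z,0)\le S$ for all $z\in\F^2$ and $\sum_\gamma g_\gamma\le\ell^2D$, then
$$\sum_w\tau(\rho(w)^{5/3})\lesssim(\log\ell)\,\ell m\,(S^2+\ell SD)^{1/3}.$$
\end{lemma}

\begin{proof}
Every line meets $\F^2\times\{0\}$ exactly once. Hence $g_\gamma\le S$ and $\rho(w)\le\sum_\gamma g_\gamma\le\ell^2S$. We may assume that $m>0$. For $S\le M\le\ell^2S$ put
$$P(w)=1_{(M,2M]}(\rho(w)),\qquad\lambda=\frac1{\ell m}\sum_w\tau(\rho(w)P(w)).$$
We shall prove that
\begin{equation}\label{weak}
M^2\lambda^3\le10S(S+\ell D).
\end{equation}
The lemma follows by summing over $M=2^aS$, since the spectrum below $S$ contributes at most $S^{2/3}\ell m$. We may assume that $\lambda>0$.

\emph{Reweighting.} Define
$$h_\gamma=\frac1\ell\sum_{w\in\gamma}P(w),\qquad g'_\gamma=h_\gamma g_\gamma h_\gamma,\qquad\rho'(w)=\sum_{\gamma\ni w}g'_\gamma,\qquad\lambda_k=\frac1m\sum_\gamma\tau(g_\gamma h_\gamma^k).$$
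The $\lambda_k$ are the moments of a probability measure on $[0,1]$, and $\lambda_1=\lambda$. Therefore
\begin{equation}\label{moments}
\lambda_3\ge\lambda^3,\qquad\lambda_3\ge\lambda\lambda_2 .
\end{equation}
We have $\sum_w\tau(\rho'(w)P(w))=\ell m\lambda_3$ and $\sum_w\tau(P(w))\le\ell m\lambda/M$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{lower}
\sum_w\tau(\rho'(w)^2)\ge\ell m\,M\lambda_3^2/\lambda .
\end{equation}

\emph{An estimate in a plane.} Let $\Pi\subset\F^3$ be a plane containing a line. It meets $\F^2\times\{0\}$ in $\ell$ points, so $\sum_{\gamma\subset\Pi}g_\gamma\le\ell S$. Consider the operator matrix $\mathsf T=(g_\gamma^{1/2}1_{w\in\gamma})_{\gamma\subset\Pi,\,w\in\Pi}$. For two lines in $\Pi$,
$$|\gamma\cap\gamma'|=\ell\,1_{\gamma=\gamma'}+1-1_{\gamma\parallel\gamma'},$$
where a line counts as parallel to itself. The matrix $(1_{\gamma\parallel\gamma'}g_\gamma^{1/2}g_{\gamma'}^{1/2})$ is positive, and the matrix $(g_\gamma^{1/2}g_{\gamma'}^{1/2})$ has norm $\|\sum_{\gamma\subset\Pi}g_\gamma\|_\infty$. Thus $\|\mathsf T\mathsf T^*\|\le2\ell S$. Consequently, for every $F:\Pi\to\N$,
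\begin{equation}\label{plane}
\sum_{\gamma\subset\Pi}\Big(\sum_{w\in\gamma}F(w)\Big)^*g_\gamma\Big(\sum_{w\in\gamma}F(w)\Big)\le2\ell S\sum_{w\in\Pi}F(w)^*F(w).
\end{equation}

\emph{The hairbrush.} Fix a line $\gamma_0$. If $\gamma\ne\gamma_0$ meets $\gamma_0$ at $w$, write $h_\gamma=k_\gamma+P(w)/\ell$, where $k_\gamma=\ell^{-1}\sum_{w'\in\gamma\setminus\gamma_0}P(w')$. Then
\begin{equation}\label{split}
g'_\gamma\le2k_\gamma g_\gamma k_\gamma+2\ell^{-2}P(w)g_\gamma P(w).
\end{equation}
Each such $\gamma$ lies in exactly one plane $\Pi\supset\gamma_0$, and the sets $\Pi\setminus\gamma_0$ are disjoint. Apply \eqref{plane} to $F=P1_{\Pi\setminus\gamma_0}$ and sum over $\Pi$. This gives
$$\sum_\gamma k_\gamma g_\gamma k_\gamma\le\frac{2S}\ell\sum_wP(w)\le\frac{2S}{\ell M}\sum_w\rho(w)\le\frac{2\ell^2SD}M ,$$
where the first sum runs over the lines $\gamma\neq\gamma_0$ that meet $\gamma_0$. The last terms in \eqref{split} add up to at most
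$$2\ell^{-2}\sum_{w\in\gamma_0}P(w)\rho(w)P(w)\le\frac{4M}\ell h_{\gamma_0}\le4\ell S\,h_{\gamma_0}.$$
The line $\gamma_0$ itself contributes $\ell g'_{\gamma_0}\le\ell S\,h_{\gamma_0}$. Altogether,
$$\sum_{w\in\gamma_0}\rho'(w)\le5\ell S\,h_{\gamma_0}+\frac{4\ell^2SD}M .$$
Multiply by $g'_{\gamma_0}$, take the trace and sum over $\gamma_0$. Comparing with \eqref{lower}, we obtain
$$\frac{M\lambda_3^2}\lambda\le5S\lambda_3+\frac{4\ell SD\lambda_2}M .$$

Suppose first that the second term on the right is the larger one. By \eqref{moments} we have $\lambda_3^2\ge\lambda^4\lambda_2$, and so $M^2\lambda^3\le8\ell SD$. If the first term is the larger one, then $M\lambda^2\le10S$ by \eqref{moments}. Lemma \ref{cordoba} gives $M\lambda\le S+\ell D$, and the product of these two bounds is \eqref{weak}.
\end{proof}

We now translate these lemmas into bounds for Schur flows. For $y\in\F^n$ let $\cc_{[y]}$ be the sum of the $\cc_{y'}$ with $y'\equiv y$ modulo $\ell$.

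\begin{coro}\label{ff}
Let $\Phi$ be a Schur flow of dimension $n\in\{1,2\}$. Let $B\in L_2(\N)\cap\N$ satisfy $\E_\ell(BB^*)\le D$.
\begin{enumerate}
\item[(i)] If $\|B\cc_{[y]}\|_\infty^2\le S$ for all $y$, then
$$\frac1\ell\sum_{j\in\F}\|\Phi_{j/\ell}B\|_4^4\le(S+\ell^{n-1}D)\|B\|_2^2 .$$
\item[(ii)] If $n=2$ and $\|B\|_\infty^2\le S$, then
$$\frac1\ell\sum_{j\in\F}\|\Phi_{j/\ell}B\|_{10/3}^{10/3}\lesssim(\log\ell)(S^2+\ell SD)^{1/3}\|B\|_2^2 .$$
\end{enumerate}
\end{coro}

\begin{proof}
For $z\in\F^n$ let $U_z=\sum_xe(z\cdot x/\ell)\rr_x$. Then $\Phi_{j/\ell}B=\sum_{y\in\F^n}U_{jy}B\cc_{[y]}$. Give the line $\{(b+jy,j)\}$ the weight $U_b^*B\cc_{[y]}B^*U_b$. Then
$$\rho(z,j)=U_z^*(\Phi_{j/\ell}B)(\Phi_{j/\ell}B)^*U_z,\qquad m=\ell^n\|B\|_2^2 .$$
Moreover $\sum_\gamma g_\gamma=\sum_zU_z^*BB^*U_z\le\ell^nD$, because averaging over $z_1$ gives $\E_\ell$. Now apply Lemmas \ref{cordoba} and \ref{hairbrush}.
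\end{proof}

\subsection{The sieve}
Let $2\le K\le N$, and let $\mathcal P$ be the set of primes in $(K,2K]$. Chebyshev's estimate gives $|\mathcal P|\gtrsim K/\log K$. Define a probability measure on $\T$ by
$$\mu=\frac1{|\mathcal P|}\sum_{\ell\in\mathcal P}\frac1\ell\sum_{j=0}^{\ell-1}\delta_{j/\ell}.$$
Its Fourier coefficient $\hat\mu(c)$ is the proportion of primes in $\mathcal P$ that divide $c$. An integer $c$ with $0<|c|\le N^5$ has at most $5\log N/\log K$ such divisors. Hence
\begin{equation}\label{gap}
0\le\hat\mu(c)\lesssim\frac{\log N}K,\qquad0<|c|\le N^5 .
\end{equation}

\begin{lemma}\label{sieve}
For $Z\in L_2(\N)$,
$$\frac1{|\mathcal P|}\sum_{\ell\in\mathcal P}\|\E_\ell Z\|_2^2\le\|\E_\infty Z\|_2^2+\frac{C\log N}K\|Z\|_2^2 .$$
The same holds for $\E'$.
\end{lemma}

\begin{proof}
The elements $Z_c=\sum_{x_1-x_1'=c}\rr_xZ\rr_{x'}$, $|c|\le2N$, are orthogonal and sum to $Z$. The left-hand side equals $\sum_c\hat\mu(c)\|Z_c\|_2^2$, and $Z_0=\E_\infty Z$. Apply \eqref{gap}.
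\end{proof}

\section{Proof of Theorems \ref{main} and \ref{maximal}}\label{proof}

In Sections \ref{oneprime} and \ref{iteration}, $\Phi$ is a Schur flow of dimension $d\le3$ and height $N\ge10$. We take $p=p_d$, so that $p=6,\,4,\,10/3$ for $d=1,2,3$.

\subsection{The estimate for one prime}\label{oneprime}
Call $A\in L_2(\N)\cap\N$ \emph{flat} if $P\le AA^*\le4P$ for some projection $P$.

\begin{lemma}\label{prime}
If $A$ is flat and $\ell\in\mathcal P$, then
$$\frac1\ell\sum_{j=0}^{\ell-1}\|\Phi_{j/\ell}A\|_p^p\lessapprox\|A\|_2^2+K\|\E_\ell(AA^*)\|_2^2+K\|\E'_\ell(A^*A)\|_2^2 .$$
\end{lemma}

\begin{proof}
Let $X=\E_\ell(AA^*)$ and $Y=\E'_\ell(A^*A)$. Both lie between $0$ and $4$. Put
$$\pi_0=1_{[0,1/K]}(X),\qquad\pi_a=1_{(2^{a-1}/K,\,2^a/K]}(X)\quad(1\le a\le\log_2(8K)),$$
and define $\pi'_b$ from $Y$ in the same way. Then $A$ is the sum of the $O((\log K)^2)$ elements $\pi_aA\pi'_b$. It suffices to estimate one of them. Let
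$$B=\pi_aA\pi'_b,\qquad S=2^{\max\{a,b\}}/K,$$
so that $1/K\le S\le8$.

We first claim that
\begin{equation}\label{mass}
KS\|B\|_2^2\le\|A\|_2^2+2K\|X\|_2^2+2K\|Y\|_2^2 .
\end{equation}
This is clear if $a=b=0$. Suppose that $a\ge\max\{b,1\}$. Since $\pi_a$ lies in the range of $\E_\ell$, we have $\|B\|_2^2\le\tau(\pi_aAA^*)=\tau(\pi_aX)$. Also $S\pi_a\le2X\pi_a$, and \eqref{mass} follows. The remaining case is symmetric.

For $c\in\F$ let $r_c=\sum_{y_d\equiv c}\cc_y$ and $B_c=Br_c$. We claim that
\begin{equation}\label{three}
\E_\ell(BB^*)\le S,\qquad\|B_c\|_\infty^2\le S,\qquad\E_\ell(B_cB_c^*)\le S^2 .
\end{equation}
The first bound holds because $\E_\ell(BB^*)\le\pi_aX\pi_a$. The projection $\pi'_b$ commutes with $r_c$, and $r_cA^*Ar_c=r_cYr_c$. So the positive element $Z=A\pi'_br_cA^*$ has norm $\|\pi'_br_cYr_c\pi'_b\|_\infty\le S$. As $B_cB_c^*=\pi_aZ\pi_a$, the second bound follows. For the third we use flatness. Since $Z=PZP$, we have $Z\le SP\le S\,AA^*$. Therefore
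$$\E_\ell(B_cB_c^*)=\pi_a\E_\ell(Z)\pi_a\le S\,\pi_aX\pi_a\le S^2 .$$

By \eqref{mass}, it remains to prove that
\begin{equation}\label{piece}
I:=\frac1\ell\sum_j\|\Phi_{j/\ell}B\|_p^p\lesssim(\log\ell)\,\ell S\|B\|_2^2 .
\end{equation}

{\bf Case $d=1$.} By \eqref{three} and Corollary \ref{ff}(i), the average of $\|\Phi_{j/\ell}B\|_4^4$ is at most $2S\|B\|_2^2$. The element $(\Phi_{j/\ell}B)r_c$ is a unitary times $B_c$, so Lemma \ref{elem}(i) gives $\|\Phi_{j/\ell}B\|_\infty^2\le\ell S$. Thus $I\le2\ell S^2\|B\|_2^2$. This suffices because $S\le8$.

{\bf Case $d=2$.} Each $\cc_{[y]}$ lies under some $r_c$. So \eqref{three} and Corollary \ref{ff}(i) give $I\le(S+\ell S)\|B\|_2^2$.

{\bf Case $d=3$.} Let $\widetilde\Phi$ be the flow of dimension two obtained by forgetting $x_3$ and $y_3$. The element $(\Phi_{j/\ell}B)r_c$ equals $\widetilde\Phi_{j/\ell}B_c$ multiplied on the left by the unitary $\sum_xe(jcx_3/\ell)\rr_x$. By \eqref{three}, Corollary \ref{ff}(ii) applies to $B_c$ with $D=S^2$. Together with Lemma \ref{elem}(i), it gives
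$$I\le\ell^{2/3}\sum_c\frac1\ell\sum_j\|\widetilde\Phi_{j/\ell}B_c\|_{10/3}^{10/3}\lesssim(\log\ell)\,\ell^{2/3}(S^2+\ell S^3)^{1/3}\|B\|_2^2 .$$
Since $\ell S\ge1$, this is \eqref{piece}.
\end{proof}

\subsection{Averaging over primes and iteration}\label{iteration}
For $u\in\Z$ let $\rr^{(u)}=\sum_{x_1=u}\rr_x$ and $\cc^{(u)}=\sum_{y_d=u}\cc_y$. Put
$$\Psi(A)=\sum_u\|\rr^{(u)}A\|_p^p+\sum_u\|A\cc^{(u)}\|_p^p=\|\E_\infty(AA^*)\|_{p/2}^{p/2}+\|\E'_\infty(A^*A)\|_{p/2}^{p/2}.$$
The following inequality is the core of the proof. Its point is that no power of $K$ multiplies the first term.

\begin{proposition}\label{onestep}
If $A\in L_2(\N)$ and $\|A\|_\infty\le N^2$, then
$$\int_\T\|\Phi_tA\|_p^p\,d\mu(t)\lessapprox\|A\|_p^p+K^2\|A\|_2^2+K^2\Psi(A).$$
\end{proposition}

\begin{proof}
Suppose first that $A$ is flat. Average Lemma \ref{prime} over $\ell\in\mathcal P$ and apply Lemma \ref{sieve} to $AA^*$ and $A^*A$. The nonzero singular values of $A$ lie in $[1,2]$, so $\|A\|_2^2+\|A\|_4^4\le5\|A\|_p^p$. Hence
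$$\int\|\Phi_tA\|_p^p\,d\mu\lessapprox\|A\|_p^p+K\|\E_\infty(AA^*)\|_2^2+K\|\E'_\infty(A^*A)\|_2^2 .$$
For $0\le v\le4$ we have $Kv^2\le v+4K^2v^{p/2}$, as one sees by separating $v\le1/K$ from $v>1/K$. Therefore
\begin{equation}\label{flatstep}
\int\|\Phi_tA\|_p^p\,d\mu\lessapprox\|A\|_p^p+K^2\Psi(A).
\end{equation}
This inequality is homogeneous, so it also holds for scalar multiples of flat elements.

In general, write $A$ as the sum of $A_0=A1_{[0,1]}(|A|)$ and of the $O(\log N)$ elements $A_\nu=A1_{(2^{\nu-1},2^\nu]}(|A|)$, $\nu\ge1$. For $\nu\ge1$ the element $2^{1-\nu}A_\nu$ is flat. Also $A_\nu A_\nu^*\le AA^*$ and $A_\nu^*A_\nu\le A^*A$. Thus $\|A_\nu\|_p\le\|A\|_p$ and $\Psi(A_\nu)\le\Psi(A)$, and \eqref{flatstep} handles these pieces. Finally $d(p-2)/2=2$, so Lemma \ref{elem}(ii) gives
$$\|\Phi_{j/\ell}A_0\|_p^p\le\|\Phi_{j/\ell}A_0\|_\infty^{p-2}\|A_0\|_2^2\le4K^2\|A\|_2^2 .\qedhere$$
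\end{proof}

Let $\mu^{*i}$ be the $i$-fold convolution of $\mu$, with $\mu^{*0}=\delta_0$.

\begin{proposition}\label{iterate}
Let $A\in L_2(\N)$ and $\|A\|_\infty\le1$. For every $i\ge0$,
$$\int_\T\|\Phi_tA\|_{p_d}^{p_d}\,d\mu^{*i}(t)\lessapprox K^{2d}\|A\|_2^2 ,$$
with constants depending only on $i$.
\end{proposition}

\begin{proof}
We use induction on $d$. We first show that
\begin{equation}\label{lowerdim}
\int\Psi(\Phi_tA)\,d\mu^{*i}(t)\lessapprox K^{2d-2}\|A\|_2^2 .
\end{equation}
Up to a unitary on the right, $\rr^{(u)}\Phi_tA$ is the image of $\rr^{(u)}A$ under the flow obtained by forgetting $x_1$ and $y_1$. Up to a unitary on the left, $(\Phi_tA)\cc^{(u)}$ is the image of $A\cc^{(u)}$ under the flow obtained by forgetting $x_d$ and $y_d$. The elements $\rr^{(u)}A$ and $A\cc^{(u)}$ are contractions, and
$$\sum_u\|\rr^{(u)}A\|_2^2=\sum_u\|A\cc^{(u)}\|_2^2=\|A\|_2^2 .$$
If $d=1$, the two flows are the identity and \eqref{lowerdim} follows. If $d\ge2$, it follows from the induction hypothesis and the inequality $\|Z\|_{p_d}^{p_d}\le\|Z\|_2^2+\|Z\|_{p_{d-1}}^{p_{d-1}}$.

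Let $a_i$ be the integral to be estimated, so that $a_0\le\|A\|_2^2$. By Lemma \ref{elem}(ii), $\|\Phi_tA\|_\infty\le N^2$ for all $t$. Apply Proposition \ref{onestep} to $\Phi_tA$ and integrate against $d\mu^{*i}(t)$. By \eqref{lowerdim},
$$a_{i+1}\lessapprox a_i+K^{2d}\|A\|_2^2 .$$
Induction on $i$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{schur}}
Let $d\le3$ first. Fix $0<\delta<1$ and take $K=N^\delta$, $i=\lceil4/\delta\rceil$ and $\nu=\mu^{*i}$. By Lemma \ref{elem}(ii) and interpolation with $L_2$, we may assume that $N$ is large in terms of $\delta$. Then \eqref{gap} gives
$$|\hat\nu(c)|\le N^{-3},\qquad0<|c|\le N^5 .$$
Let $\chi(t)=(1-N^2|t|)_+$ on $\T$. Its Fourier coefficients are non-negative and have sum $1$. They satisfy $\hat\chi(0)=N^{-2}$ and $\hat\chi(c)\le N^2/c^2$. Hence, for every $t$,
$$\chi*\nu(t)\ge N^{-2}-N^{-3}-2N^{-3}\ge\tfrac12N^{-2}.$$

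Let $\|A\|_\infty\le1$ and $\phi(t)=\|\Phi_tA\|_{p_d}^{p_d}$. By Lemma \ref{elem}(iii), $\phi(t)\lesssim\phi(t')$ whenever $|t-t'|\le N^{-2}$. So Proposition \ref{iterate} gives
$$\int_\T\phi\,dt\le2N^2\iint\phi(t)\chi(t-t')\,dt\,d\nu(t')\lesssim\int\phi\,d\nu\lessapprox N^{2d\delta}\|A\|_2^2 .$$
Since $\delta$ is arbitrary, we have shown that for every $\eps>0$ and $A\in L_2(\N)\cap\N$,
$$\|\Phi_tA\|_{L_{p_d}(\T;L_{p_d}(\N))}\le C_\eps N^\eps\|A\|_2^{2/p_d}\|A\|_\infty^{1-2/p_d}.$$

This is a bound on the real interpolation space $(L_2,L_\infty)_{1-2/p_d,1}$; see \cite[Section 3.5]{BL}. Real interpolation with the isometry on $L_2$, together with reiteration, proves the theorem for $2\le p<p_d$. For $p\ge p_d$, interpolate between an exponent $r<p_d$ and the $L_\infty$ bound in Lemma \ref{elem}(ii). The resulting norm is $O\big(N^{\frac d2(1-r/p)+\eps}\big)$. As $r\uparrow p_d$, the exponent $\frac d2(1-r/p)$ tends to $\frac d2-\frac{d+2}p=2s_p$.

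Now let $d\ge4$ and $p\ge10/3$. Split the projections $\rr_x$ according to the value of $(x_4,\dots,x_d)$. On each piece the flow has dimension three, up to a unitary on the right. Using both inequalities in Lemma \ref{elem}(i) and the case $d=3$, we obtain the bound $N^{\beta+\eps}$ with
$$\beta=(d-3)\Big(\frac12-\frac1p\Big)+\frac32-\frac5p=2s_p .$$
This proves Theorem \ref{schur}.\qed

\subsection{Transference}
We use a finite form of the standard transference between Fourier and Schur multipliers; compare \cite{NR}. Let $X=\Z^d\cap[-2N,2N]^d$ and $Y=\Z^d\cap[-N,N]^d$. Let $\N=\M\otimes B(\ell_2(X))$, with matrix units $e_{xy}$, and put
$$Tf=\sum_{x\in X,\,y\in Y}\hat f(x-y)\otimes e_{xy}.$$

\begin{lemma}\label{toeplitz}
Let $1<p<\infty$. If $f\in L_p(\M)$ and $\hat f$ is supported in $Y$, then
$$N^{d/p}\|f\|_p\lesssim\|Tf\|_p\lesssim N^{d/p}\|f\|_p .$$
\end{lemma}

\begin{proof}
For $g\in\M$, the matrix $Tg$ is a corner of the operator of multiplication by $z\mapsto\alpha_z(g)$. So $T$ is contractive on $L_\infty$. Also
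$$Tg=\int_{\T^d}\alpha_z(g)\otimes\sum_{x\in X,\,y\in Y}e((y-x)\cdot z)e_{xy}\,dz ,$$
and the scalar matrix here has rank one and norm at most $|X|$. So $T$ has norm at most $|X|$ on $L_1$. By interpolation, its norm on $L_r$ is at most $|X|^{1/r}$ for all $r$. This gives the upper bound.

Each $k\in Y$ has exactly $|Y|$ representations $x-y$. Hence $(\tau\otimes{\rm Tr})((Tg)^*Tf)=|Y|\tau(g^*f)$ for all $g\in L_{p'}(\M)$. The lower bound follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There is an integer matrix $\mathsf S$ with $Q(x-y)=Q(x)+Q(y)-x\cdot\mathsf Sy$. Put
$$\rr_x=1\otimes e_{xx},\qquad\cc_v=\sum_{y\in X:\,-\mathsf Sy=v}1\otimes e_{yy}.$$
These projections define a Schur flow $\Phi$ of height $O(N)$. The matrices $T(e^{itQ(D)}f)$ and $\Phi_{t/2\pi}(Tf)$ differ by diagonal unitaries on the left and on the right. If $\hat f$ is supported in $Y$, Theorem \ref{schur} and Lemma \ref{toeplitz} therefore give
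\begin{equation}\label{local}
\Big(\int_0^{2\pi}\|e^{itQ(D)}f\|_p^p\,dt\Big)^{1/p}\lesssim N^{2s_p+\eps}\|f\|_p .
\end{equation}

Write $(1+|k|^2)^{-s}=\sum_{j\ge0}m_j(k)$ by means of a smooth dyadic partition of unity. The symbol $m_j$ is supported in $|k|\lesssim2^j$, and its kernel has $L_1(\T^d)$ norm $O(2^{-2js})$. Since $\alpha$ is isometric on $L_p(\M)$, we get $\|m_j(D)f\|_p\lesssim2^{-2js}\|f\|_p$. Apply \eqref{local} to each $m_j(D)f$ with $\eps<2(s-s_p)$, and sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Every $f\in L_p(\M)$ is the sum of a series of bounded elements whose $L_p$ norms add up to at most $2\|f\|_p$. Majorants can be added, so we may assume that $f$ is bounded.

Let $v(t)$ be the real or the imaginary part of $e^{itQ(D)}m_j(D)f$. It is a trigonometric polynomial in $t$ of degree $R\lesssim2^{2j}$. Thus $v=V*v$, where $V$ is a de la Vall\'ee Poussin kernel with $\|V\|_1\lesssim1$ and $\|V\|_\infty\lesssim2^{2j}$. The function $x\mapsto x^{1/p}$ is operator concave and operator monotone. Therefore, for every $t$,
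$$\pm v(t)\le\int|v(t')|\,|V(t-t')|\,dt'\le\|V\|_1^{1/p'}\|V\|_\infty^{1/p}\Big(\int|v(t')|^p\,dt'\Big)^{1/p}.$$
The right-hand side does not depend on $t$. By \eqref{local}, its $L_p$ norm is
$$O\big(2^{j(2/p+2s_p+\eps-2s)}\|f\|_p\big).$$
Since $p\ge p_d$, we have $2/p+2s_p=d(\frac12-\frac1p)<2s$. For small $\eps$ these majorants are summable over $j$, and their sum over $j$ and over the two choices of $v$ is the required element $a$.
\end{proof}

\section{Applications}\label{Appi}

Throughout this section, $(d,p,s)$ is as in Theorem \ref{main}. In each model Theorem \ref{maximal} applies as well, in its own range of exponents.

\subsection{Operator-valued setting}
Let $\T^d$ act by translation on $L_\infty(\T^d)\bar\otimes\M$. Then $L=-(2\pi)^{-2}\Delta\otimes{\rm id}$, and Theorem \ref{main} reads as follows.

\begin{theorem}\label{opval}
For every semifinite von Neumann algebra $\M$,
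$$\|e^{itQ(D)}(I+L)^{-s}f\|_{L_p([0,2\pi]\times\T^d;L_p(\M))}\le C\|f\|_{L_p(\T^d;L_p(\M))},$$
with $C$ independent of $\M$.
\end{theorem}

The next proposition shows that this cannot be deduced from a square function form of \eqref{BD}.

\begin{proposition}\label{failure}
Let $d\ge2$, $p>2$ and $N\ge1$. There is a function $f:\T^d\to M_N(\mathbb C)$ with frequencies in $[0,N]^d$ such that $\|e^{itL}f\|_p=N$ for every $t$, while
$$\Big\|\Big(\sum_k\hat f(k)\hat f(k)^*\Big)^{1/2}\Big\|_p=\Big\|\Big(\sum_k\hat f(k)^*\hat f(k)\Big)^{1/2}\Big\|_p=N^{\frac12+\frac1p}.$$
\end{proposition}

\begin{proof}
Take $f(z)=\sum_{a,b=1}^Ne(az_1+bz_2)e_{ab}$. The entries of $e^{itL}f(z)$ are
$$e(az_1)e^{ita^2}\cdot e(bz_2)e^{itb^2}.$$
So this matrix has rank one and norm $N$. Both sums in the statement equal $N$ times the identity.
\end{proof}

The other natural substitute for the square function, $(\sum_k\|\hat f(k)\|_p^2)^{1/2}$, is not controlled by $\|f\|_p$. Diagonal matrices $f=\sum_ke(k\cdot z)e_{kk}$ show this.

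\begin{proposition}\label{sharp}
Let $\M=L_\infty(\T^d)$, $Q(k)=|k|^2$ and $2\le p<\infty$. The conclusion of Theorem \ref{main} fails for $s<s_p$, and the conclusion of Theorem \ref{maximal} fails for $s<\frac d2(\frac12-\frac1p)$.
\end{proposition}

\begin{proof}
Single characters show that $s\ge0$ is necessary. Let $N$ be an odd prime and
$$f(z)=\sum_{k\in[1,N]^d}e\big(k\cdot z-|k|^2/N\big).$$
Expand the chirp $e(-k_a^2/N)$ in characters of $\Z/N\Z$. Gauss sums have modulus $\sqrt N$, so $\|f\|_\infty\lesssim N^{d/2}(\log N)^d$. For $s\ge0$, Bernstein's inequality then gives
$$\|(I+L)^sf\|_p\lesssim N^{2s+d/2}(\log N)^d .$$
On the other hand, $|e^{itL}f(z)|\gtrsim N^d$ when $|z|\le c/N$ and $|t-2\pi/N|\le c/N^2$, for a small $c>0$. So the space-time norm of $e^{itL}f$ is at least a multiple of $N^{d-(d+2)/p}$. Its $L_p$ norm at time $2\pi/N$ is at least a multiple of $N^{d-d/p}$. Let $N\to\infty$.
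\end{proof}

\subsection{Quantum tori}
Let $\T^d_\theta$ be the quantum torus with generators $U_1,\dots,U_d$; see \cite{CXY}. The gauge action $\alpha_z(U^k)=e(k\cdot z)U^k$ preserves the trace. Its generator $L$ satisfies $LU^k=|k|^2U^k$.

\begin{theorem}
For every $\theta$ and every semifinite von Neumann algebra $\M$,
$$\|e^{itQ(D)}(I+L)^{-s}f\|_{L_p([0,2\pi];L_p(\T^d_\theta\bar\otimes\M))}\le C\|f\|_{L_p(\T^d_\theta\bar\otimes\M)},$$
with $C$ independent of $\theta$ and $\M$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to $\alpha\otimes{\rm id}$.
\end{proof}

When $\M=\mathbb C$, $d=2$ and $Q(k)=|k|^2$, the critical case $p=4$ also follows from \eqref{BD} by expanding the fourth power. That argument is not available with operator coefficients, or at the exponent $10/3$.

\subsection{Matrix algebras}
Let $S_p$ be the Schatten class over $\ell_2(\Z^d)$.

\begin{theorem}
For every $A=(a_{xy})\in S_p$,
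$$\int_0^{2\pi}\Big\|\Big(\frac{e^{it|x-y|^2}}{(1+|x-y|^2)^s}\,a_{xy}\Big)_{x,y}\Big\|_{S_p}^p\,dt\le C\|A\|_{S_p}^p .$$
The inequality fails for $s<s_p$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the action $\alpha_z(e_{xy})=e((x-y)\cdot z)e_{xy}$. For the converse, take the Toeplitz matrices with entries $\int f(z)e((y-x)\cdot z)\,dz$, $x\in X$, $y\in Y$, of the scalar functions $f$ used in Proposition \ref{sharp}. Their Schatten norms equal $\|Tf\|_p$, so Lemma \ref{toeplitz} transfers the lower bounds.
\end{proof}

For $d=1$, the fixed-time estimate in \cite{FHW} for this model asks for $s\ge|\frac12-\frac1p|$. After integration in time, every $s>0$ suffices for $2\le p\le6$.

\subsection{Group von Neumann algebras}
Let $G$ be a discrete group and $b:G\to\Z^d$ a homomorphism. Then $\psi(g)=|b(g)|^2$ is a conditionally negative length. The abelianization of the free group on $d$ generators is an example.

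\begin{theorem}
For every finitely supported $f=\sum_gf_g\lambda(g)$ in the group von Neumann algebra of $G$,
$$\int_0^{2\pi}\Big\|\sum_g\frac{e^{it\psi(g)}}{(1+\psi(g))^s}f_g\lambda(g)\Big\|_p^p\,dt\le C\|f\|_p^p ,$$
with $C$ independent of $G$ and $b$.
\end{theorem}

\begin{proof}
The formula $\alpha_z(\lambda(g))=e(b(g)\cdot z)\lambda(g)$ defines a trace-preserving action of $\T^d$, and $L\lambda(g)=\psi(g)\lambda(g)$. Apply Theorem \ref{main}.
\end{proof}

\end{document}
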